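\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,hmargin=2.5cm,vmargin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thrm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\newtheorem*{rmk}{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\CP}{\mathbb{C}\mathbf{P}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\wt}{{\textstyle\bigwedge^2}}

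\begin{document}

\title{Non-algebraic fundamental groups of quasi-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U$ be the complement of a divisor in a compact K\"ahler manifold. We prove that $\pi_1(U)$ need not be the fundamental group of a smooth quasi-projective variety. Our examples are torsion-free nilpotent groups of class two, obtained from twistor families of complex tori. They are not commensurable with the fundamental group of any normal complex variety, and they do not have the profinite completion of such a group.

We also find a quasi-K\"ahler group which is not quasi-projective, although it has a quasi-projective subgroup of index two.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and preliminaries}

A \emph{quasi-K\"ahler manifold} is the complement of a normal crossing divisor in a connected compact K\"ahler manifold. By resolution of singularities, smooth quasi-projective varieties over $\CC$ are of this kind. The fundamental groups of these two classes of manifolds are called \emph{quasi-K\"ahler} and \emph{quasi-projective} groups. For compact manifolds one speaks of \emph{K\"ahler} and \emph{projective} groups.

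Voisin discovered that compact K\"ahler manifolds have more homotopy types than projective ones (\cite{V04}, \cite{V06}). The fundamental group, however, does not see the difference. K\"ahler groups were shown to be projective by Baues and Riesterer in the virtually abelian case (\cite{BR}), by Claudon in the linear case (\cite{Cl}, following \cite{CCE}), and by Claudon, H\"oring and Lin for threefolds (\cite{CHL}). A recent preprint of Jiang and Li (\cite{JL}) gives a proof for all K\"ahler groups.

The non-compact question, \emph{whether every quasi-K\"ahler group is quasi-projective}, is recorded as an open problem in Suciu's survey (\cite{Su}, Subsection 8.2). As far as we know, it has remained open, and the known restrictions on these groups (see e.g.\ \cite{Mo}, \cite{Ar}, \cite{AN}, \cite{DPS}) have not separated the two classes.

We show that the answer is negative, already for linear groups. To a module over a quaternion algebra $D$, defined over a number field, we attach a nilpotent group $\Gamma$ of class two. Theorem~\ref{main} says that $\Gamma$ is always quasi-K\"ahler, and gives an arithmetic condition on $D$ which is necessary and sufficient for $\Gamma$ to be quasi-projective. The condition fails, for instance, for the algebra
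\[
D=\bigl(1+i,\ \sqrt{3+9i}\,\bigr)\quad\text{over the field}\quad \QQ\bigl(i,\sqrt{3+9i}\,\bigr).
\]
When it fails, one cannot make $\Gamma$ algebraic by passing to a commensurable group, by multiplying it by another group, or by allowing normal singularities.

The method comes from Rogov's work on non-algebraic deformations of flat K\"ahler manifolds (\cite{Ro}). There a flat manifold is moved in a twistor family, and the classes which keep type $(1,1)$ along the family are the $\SU(2)$-invariant ones, which cannot be ample. We turn the invariant classes into the commutator relations of a group. The group then remembers the family, and the Albanese torus of any smooth variety with this fundamental group has to be one of its members.

Several other ingredients are borrowed as well. The idea of forcing endomorphisms on a Hodge structure, so as to exclude a polarisation, is due to Voisin. Her paper \cite{V04} also contains an argument of Deligne which recognises Hodge substructures from the cup product, and we use a variant of it. It is well known that $\CC^*$-bundles over tori give Heisenberg groups; see \cite{AC}, Section 6, and \cite{Sh}.

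A second motivation is the problem of deciding which lattices in nilpotent Lie groups are quasi-projective, studied in small rank by Shimoji (\cite{Sh}). Our examples show that the answer depends on the lattice, and not only on the Lie group.

The rest of this section collects the tools from Hodge theory and introduces the groups. In Section~\ref{main section} we state the criterion, describe the twistor picture behind it, and prove it. Section~\ref{examples section} contains the explicit counterexamples. Among them are an eight-dimensional one, fibred over a flat K\"ahler fourfold, and one with $b_1=0$.

\subsection{Cup products on algebraic varieties}

Varieties are irreducible and defined over $\CC$. Unless another field is indicated, duals, tensor products and exterior powers of rational vector spaces are taken over $\QQ$. A subscript $\RR$ or $\CC$ denotes extension of scalars. Two groups are \emph{commensurable} if they have isomorphic subgroups of finite index.

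For a connected space or a group $X$ we write
\[
C(X):=\ker\bigl(\wt H^1(X,\QQ)\xrightarrow{\ \cup\ }H^2(X,\QQ)\bigr).
\]

\begin{lemma}\label{cup}
Let $\Pi$ and $\Delta$ be finitely generated groups.
\begin{itemize}
\item[(1)] If $X$ is a connected CW-complex with $\pi_1(X)=\Pi$, then $C(X)=C(\Pi)$.
\item[(2)] Let $\Pi\supset\Pi_2\supset\Pi_3\supset\dots$ be the lower central series. The inclusion of $C(\Pi)$ into $\wt H^1(\Pi,\QQ)$ is dual to the commutator map
\[
\wt\bigl((\Pi/\Pi_2)\otimes\QQ\bigr)\to(\Pi_2/\Pi_3)\otimes\QQ .
\]
\item[(3)] $C(\Pi\times\Delta)=C(\Pi)\oplus C(\Delta)$.
\end{itemize}
\end{lemma}

Here (1) holds because $H^2(\Pi,\QQ)\to H^2(X,\QQ)$ is injective, (2) is Sullivan's exact sequence (\cite{Sul}), and (3) is the K\"unneth formula.

\begin{df}
Let $H$ be a finite-dimensional vector space over a field $k$ of characteristic zero, and let $C\subset\wt H$ be a subspace. Fix an algebraically closed field $\Omega\supset k$; for $k=\QQ$ we take $\Omega=\CC$. A \emph{null plane} is a two-dimensional subspace $P\subset H_\Omega$ with $\wt P\subset C_\Omega$. We denote by $\cA(H,C)$ the algebra of those endomorphisms of $H^*$ whose transposes preserve every null plane.
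\end{df}

The null planes form a closed subset of the Grassmannian, defined over $k$. Hence the formation of $\cA(H,C)$ commutes with extensions of $k$.

Now let $X$ be a normal variety. By the theorems of Chow and Hironaka there is a projective birational morphism $\nu\colon X'\to X$, where $X'$ is the complement of a simple normal crossing divisor in a smooth projective variety. The fibres of $\nu$ are connected, so $\nu^*$ is injective on $H^1$. We need the following part of mixed Hodge theory (\cite{De}; for the canonical bigrading see also \cite{PS}, Section 3.1).

\begin{thrm}[Deligne]\label{Deligne}
There is a decomposition $H^1(X,\CC)=I^{1,0}\oplus I^{0,1}\oplus I^{1,1}$, preserved by the automorphisms of $X$, with the following properties.
\begin{itemize}
\item[(1)] $I^{0,1}=\overline{I^{1,0}}$, and $I^{1,0}\oplus I^{0,1}$ is a polarisable rational Hodge structure of weight one.
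\item[(2)] The classes in $F^1:=I^{1,0}\oplus I^{1,1}$ are represented on $X'$ by logarithmic $1$-forms. A logarithmic $2$-form with zero class in $H^2(X',\CC)$ vanishes.
\item[(3)] $C(X)_\CC$ is a bigraded subspace of $\wt H^1(X,\CC)$.
\end{itemize}
\end{thrm}

The last property holds because the cup product is a morphism of mixed Hodge structures. The second tool is the logarithmic version of the Castelnuovo--de Franchis theorem (\cite{Ba}; see also \cite{Ar}, \cite{Cat}).

\begin{thrm}\label{CdF}
Let $\alpha_1,\alpha_2$ be linearly independent logarithmic $1$-forms on $X'$ with $\alpha_1\wedge\alpha_2=0$. Then there is a surjective morphism $g\colon X'\to\Sigma$ onto a smooth curve, with connected general fibre, such that $\alpha_1$ and $\alpha_2$ are pull-backs of logarithmic forms on $\Sigma$.
\end{thrm}

We will apply it through the next lemma.

\begin{lemma}\label{planes in F}
Let $X$ be a normal variety and let $P\subset F^1$ be a null plane for $C(X)$. Then either $P$ is defined over $\QQ$, or $P$ meets another null plane in a line.
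\end{lemma}

\begin{proof}
By Theorem~\ref{Deligne}(2), a basis of $P$ gives forms $\alpha_1,\alpha_2$ as in Theorem~\ref{CdF}. Let $g\colon X'\to\Sigma$ be the resulting morphism. It is surjective on fundamental groups, so $g^*$ is injective on $H^1$.

We claim that $g$ is constant on the fibres of $\nu$. These are connected and projective. If the claim fails, some smooth projective curve $Y$ maps to a fibre of $\nu$ and dominates $\Sigma$. Then $H^1(\Sigma,\CC)\to H^1(Y,\CC)$ is injective, so $\alpha_1$ has non-zero class on $Y$. This is absurd, since the class of $\alpha_1$ comes from $X$.

As $\nu$ is proper and surjective, $g$ descends to a continuous map $X\to\Sigma$. Let $W\subset H^1(X,\CC)$ be the image of $H^1(\Sigma,\CC)$. It is defined over $\QQ$ and contains $P$. If $W=P$, we are done.

Otherwise take a non-zero $x\in P$ and put $W_x:=\{y\in W\mid x\cup y=0\}$. If $\Sigma$ is not compact, then $W_x=W$. If $\Sigma$ is compact, then $\dim W\ge4$ and $W_x$ has codimension at most one. In both cases $\dim W_x\ge3$. Any $y\in W_x\setminus P$ spans, together with $x$, a second null plane.
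\end{proof}

\subsection{Heisenberg lattices}

Let $K$ be a number field of degree $d$. Let $D$ be a quaternion algebra over $K$, possibly isomorphic to $\Mat_2(K)$. We write $D_0\subset D$ for the space of \emph{pure} quaternions, that is, those of reduced trace zero. The square of a pure quaternion lies in $K$. For the basic facts on these algebras we refer to \cite{Vo}.

Let $M$ be a non-zero finitely generated left $D$-module, regarded as a rational vector space. Its space of \emph{invariant forms} is
\[
C_M:=\{\psi\in\wt M^*\mid \psi(ax,y)+\psi(x,ay)=0\ \text{ for all } a\in D_0,\ x,y\in M\}.
\]
Put $Z:=C_M^*$, and let $c\colon\wt M\to Z$ be the surjection dual to the inclusion of $C_M$.

\begin{df}
Choose lattices $\Lambda\subset M$ and $L\subset Z$ with $c(\Lambda,\Lambda)\subset L$. The set $\Gamma=\Lambda\times L$ with the product
\[
(\lambda,\mu)(\lambda',\mu')=\bigl(\lambda+\lambda',\ \mu+\mu'+c(\lambda,\lambda')\bigr)
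\]
is called a \emph{Heisenberg lattice} of $M$.
\end{df}

The same formula makes $N:=M_\RR\times Z_\RR$ a nilpotent Lie group, in which $\Gamma$ is a cocompact lattice. The commutator in $N$ is given by $2c$. Thus Lemma~\ref{cup}(2) yields
\begin{equation}\label{pair}
H^1(\Gamma',\QQ)=M^*,\qquad C(\Gamma')=C_M
\end{equation}
for every subgroup $\Gamma'\subset\Gamma$ of finite index.

\subsection{Examples.}\label{first examples}
We will need two cases. In each of them the map $c$ written below is surjective and its components are invariant forms. The dimension count in Lemma~\ref{linear algebra} shows that there are no other invariant forms.
\begin{itemize}
\item[(1)] Let $D=\Mat_2(K)$ and $M=K^2$. Then $Z=K$ and $c(x,y)=x_1y_2-x_2y_1$. The group $\Gamma$ has rank $3d$. It is commensurable with the group of unitriangular $3\times3$ matrices over the ring of integers $\OO_K$.
\item[(2)] Let $D$ be arbitrary and $M=D$. Then $Z=D_0$ and $c(x,y)=\bar xy-\bar yx$. The group $\Gamma$ has rank $7d$. If $K=\QQ$ and $D$ is definite, $N$ is the usual quaternionic Heisenberg group.
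\end{itemize}

\section{Quasi-projectivity of Heisenberg lattices}\label{main section}

The algebra $D_\RR$ is a product of copies of $\HH$, $\Mat_2(\RR)$ and $\Mat_2(\CC)$. Hence the set
\[
\cS:=\{q\in (D_0)_\RR\mid q^2=-1\}
\]
is not empty. Multiplication by $q\in\cS$ is a complex structure on $M_\RR$, and we denote the complex torus $(M_\RR/\Lambda,q)$ by $T_q$. We call $(T_q)_{q\in\cS}$ the \emph{twistor family} of $M$. Here is our main result.

\begin{thrm}\label{main}
Let $D$ be a quaternion algebra over a number field $K$, and let $\Gamma$ be a Heisenberg lattice of a $D$-module $M$. Then $\Gamma$ is the fundamental group of an aspherical quasi-K\"ahler manifold. Moreover, the following are equivalent:
\begin{itemize}
\item[(1)] $\Gamma$ is quasi-projective;
\item[(2)] for some finitely generated group $\Delta$, the group $\Gamma\times\Delta$ is commensurable with the fundamental group of a normal variety;
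\item[(3)] the torus $T_q$ is algebraic for some $q\in\cS$;
\item[(4)] there exists $b\in D_0$ such that $\sigma(b^2)$ is a negative real number for every embedding $\sigma\colon K\to\CC$.
\end{itemize}
\end{thrm}

\subsection{Twistor families of tori: the heuristics}

Suppose for a moment that $K=\QQ$ and $D_\RR=\HH$. Then $M_\RR/\Lambda$ is a flat hyperk\"ahler manifold, $\cS\simeq\CP^1$ is its twistor sphere, and $C_M$ is the space of $\SU(2)$-invariant rational classes of degree two.

A rational class has type $(1,1)$ either on finitely many $T_q$ or on all of them. The second possibility means that the class is invariant, and an invariant class is never ample. So only countably many $T_q$ can be algebraic. This argument goes back to Fujiki and Verbitsky (\cite{Fu}, \cite{Ve}). Rogov extended it to all flat K\"ahler manifolds with a non-zero holomorphic $2$-form (\cite{Ro}, Section 2).

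The invariant classes define a principal $(\CC^*)^r$-bundle over each $T_q$. These bundles are quasi-K\"ahler, and they all have fundamental group $\Gamma$. Knowing that a very general $T_q$ is non-algebraic is therefore of no use: one algebraic member already makes $\Gamma$ quasi-projective. We need the countable set of exceptions to be \emph{empty}. Over $\QQ$ it never is, and this is the reason for working over a number field.

We must also rule out varieties which have the group $\Gamma$ but bear no resemblance to our bundles. For this we show that the cup product alone forces the mixed Hodge structure on $H^1$ to be pure and to belong to the twistor family.

\subsection{Linear algebra of invariant forms.}

Put $H:=M^*$. The algebra $D_\CC$ is a product of copies of $\Mat_2(\CC)$, indexed by the embeddings $\sigma\colon K\to\CC$. Accordingly,
\[
H_\CC=\bigoplus_\sigma H_\sigma,\qquad H_\sigma=A_\sigma\otimes_\CC B_\sigma,
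\]
where $\dim A_\sigma=2$ and $\dim B_\sigma=m:=\frac12\dim_KM$. The transposes of the elements of $D_\CC$ are the operators $\bigoplus_\sigma a_\sigma\otimes1$ with $a_\sigma\in\End(A_\sigma)$. Such an operator comes from $(D_0)_\CC$ exactly when all the $a_\sigma$ are traceless.

\begin{lemma}\label{linear algebra}
We have
\[
(C_M)_\CC=\bigoplus_\sigma\wt A_\sigma\otimes\Sym^2B_\sigma ;
\]
in particular, $\dim C_M=dm(m+1)/2$. The null planes of $(H,C_M)$ are the planes $A_\sigma\otimes\beta$ with $0\ne\beta\in B_\sigma$, and $\cA(H,C_M)=D$. If $D\not\simeq\Mat_2(\QQ)$, then no null plane is defined over $\QQ$.
\end{lemma}

\begin{proof}
{\bf Step 1.} The space $(C_M)_\CC$ consists of the invariants of the Lie algebra $\bigoplus_\sigma\mathfrak{sl}(A_\sigma)$ in $\wt H_\CC$. The summands $H_\sigma\otimes H_\tau$ with $\sigma\ne\tau$ have no invariants. In
\[
\wt H_\sigma=\bigl(\wt A_\sigma\otimes\Sym^2B_\sigma\bigr)\oplus\bigl(\Sym^2A_\sigma\otimes\wt B_\sigma\bigr)
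\]
the invariants form the first summand. This gives the formula.

{\bf Step 2.} Let $\omega_\sigma$ generate $\wt A_\sigma$. The bivector $\sum\omega_\sigma\otimes s_\sigma$ has rank $2\sum\operatorname{rk}s_\sigma$. So it has rank two precisely when a single $s_\sigma$ is non-zero and $s_\sigma=\beta^2$. The corresponding plane is $A_\sigma\otimes\beta$.

{\bf Step 3.} The operators $\bigoplus a_\sigma\otimes1$ preserve all these planes. Conversely, an operator which preserves them preserves each $H_\sigma$. In a basis of $A_\sigma$, its restriction to $H_\sigma$ is a $2\times2$ matrix with entries in $\End(B_\sigma)$. Each entry preserves every line in $B_\sigma$, hence is a scalar. Thus $\cA(H,C_M)=D$.

Finally, a null plane defined over $\QQ$ gives a $D$-module of dimension two over $\QQ$. Since $D$ is simple, this forces $D\simeq\Mat_2(\QQ)$.
\end{proof}

\subsection{Construction of the quasi-K\"ahler manifolds.}

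\begin{prop}\label{construction}
Let $r=\dim Z$. For every $q\in\cS$ there is a holomorphic principal $(\CC^*)^r$-bundle $U_q\to T_q$ such that:
\begin{itemize}
\item[(1)] $U_q$ is aspherical and $\pi_1(U_q)\simeq\Gamma$;
\item[(2)] $U_q$ is quasi-K\"ahler;
\item[(3)] if $T_q$ is algebraic, then $U_q$ is quasi-projective.
\end{itemize}
\end{prop}

\begin{proof}
This is the Appell--Humbert construction. The definition of $C_M$ gives $c(qx,y)=-c(x,qy)$, so the form $c(x,qy)$ is symmetric. Define $h\colon M_\RR\times M_\RR\to Z_\CC$ by
\[
h(x,y):=c(x,y)-\sqrt{-1}\,c(x,qy).
\]
Then
\[
h(x,qy)=\sqrt{-1}\,h(x,y),\qquad h(x,y)-h(y,x)=2c(x,y).
\]
For $(\lambda,\mu)\in N$ and $(x,w)\in M_\RR\times Z_\CC$ put
\begin{equation}\label{action}
(\lambda,\mu)\cdot(x,w):=\bigl(x+\lambda,\ w+\mu+h(\lambda,x)+\tfrac12h(\lambda,\lambda)\bigr).
\end{equation}
By the first identity, these maps are holomorphic on $(M_\RR,q)\times Z_\CC$. By the second,
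\[
h(\lambda,\lambda')+\tfrac12h(\lambda,\lambda)+\tfrac12h(\lambda',\lambda')
=c(\lambda,\lambda')+\tfrac12h(\lambda+\lambda',\lambda+\lambda'),
\]
which says that \eqref{action} is an action of $N$.

The subgroup $L$ acts by translations of $Z_\CC$, and $\Gamma/L=\Lambda$ acts by translations of $M_\RR$. So $\Gamma$ acts freely and properly. The quotient $U_q$ is a principal bundle over $T_q$ with group $Z_\CC/L\simeq(\CC^*)^r$, and (1) holds.

Let $\mathcal L_1,\dots,\mathcal L_r$ be the associated line bundles. Then $U_q$ is the complement of a normal crossing divisor in the associated $(\CP^1)^r$-bundle
\[
\overline U_q=\mathbf P(\mathcal L_1\oplus\OO)\times_{T_q}\dots\times_{T_q}\mathbf P(\mathcal L_r\oplus\OO).
\]
The projectivisation of a holomorphic vector bundle over a compact K\"ahler manifold is K\"ahler (\cite{V02}, Prop.\ 3.18). Over a projective manifold it is projective. This proves (2) and (3).
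\end{proof}

\begin{rmk}
One can also realise $\Gamma$ by a \emph{Stein} quasi-K\"ahler manifold. The projection $M_\CC\to M^{1,0}$ makes the Stein manifold $M_\CC/\Lambda\simeq(\CC^*)^{\dim M}$ an affine bundle over $T_q$, which is compactified by a projective bundle. The pull-back of $U_q$ to $M_\CC/\Lambda$ is therefore quasi-K\"ahler and homotopy equivalent to $U_q$. It is Stein, being closed in the total space of the pull-back of $\bigoplus(\mathcal L_j\oplus\mathcal L_j^{-1})$.
\end{rmk}

\subsection{Hodge structures compatible with the cup product.}

The next proposition is the central step.

\begin{prop}\label{rigidity}
Assume that $D\not\simeq\Mat_2(\QQ)$. Let $X$ be a normal variety with
\[
H^1(X,\QQ)=H\oplus H',\qquad C(X)=C_M\oplus C',
\]
where $H=M^*$ and $C'\subset\wt H'$. Then $H$ is a Hodge substructure of $I^{1,0}\oplus I^{0,1}$, and it coincides with the Hodge structure $H^1(T_q,\QQ)$ for some $q\in\cS$. In particular, this torus $T_q$ is algebraic.
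\end{prop}

\begin{proof}
{\bf Step 1.} The rank of a bivector is additive in direct sums. So a null plane for $C(X)$ either lies in $H'_\CC$ or is one of the planes $A_\sigma\otimes\beta$ of Lemma~\ref{linear algebra}. This has two consequences.

First, for a fixed $\sigma$, the planes $A_\sigma\otimes\beta$ form a connected component of the set of null planes. Second, $A_\sigma\otimes\beta$ meets every other null plane only at the origin. Since it is not defined over $\QQ$, Lemma~\ref{planes in F} gives
\begin{equation}\label{not in F}
A_\sigma\otimes\beta\not\subset F^1\qquad\text{for all $\sigma$ and all }\beta\ne0.
\end{equation}

{\bf Step 2.} Let $\theta$ be the projector of $H^1(X,\CC)$ onto $F^1$ along $I^{0,1}$. For $t\in\RR$ the operator $e^{t\theta}$ acts on $I^{j,k}$ as multiplication by $e^{tj}$. By Theorem~\ref{Deligne}(3) it preserves $C(X)_\CC$, so it permutes the null planes. By continuity in $t$ it preserves each connected component of the set of null planes. Hence it preserves $H_\sigma$ and permutes the planes $A_\sigma\otimes\beta$.

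By Lemma~\ref{linear algebra}, the restriction of $e^{t\theta}$ to $H_\sigma$ then normalises the algebra $\End(A_\sigma)\otimes1$. So $[\theta,\cdot\,]$ is a derivation of this algebra. All derivations of a matrix algebra are inner, and the centraliser of $\End(A_\sigma)\otimes1$ is $1\otimes\End(B_\sigma)$. We conclude that
\[
\theta|_{H_\sigma}=a\otimes1+1\otimes a'
\]
for some $a\in\End(A_\sigma)$ and $a'\in\End(B_\sigma)$.

{\bf Step 3.} The equation $\theta^2=\theta$ gives
\[
2\,a\otimes a'\in\End(A_\sigma)\otimes1+1\otimes\End(B_\sigma).
\]
Thus $a\otimes a'$ vanishes in $(\End(A_\sigma)/\CC)\otimes(\End(B_\sigma)/\CC)$, and one of $a$, $a'$ is a scalar. Hence $\theta|_{H_\sigma}$ has the form $p\otimes1$ or $1\otimes p$ for a projector $p$.

The image of $\theta$ is $F^1$. By \eqref{not in F}, in the first case $p\ne1$, and in the second case $p=0$. In either case
\[
\theta|_{H_\sigma}=p_\sigma\otimes1,\qquad\text{where $p_\sigma$ is a projector of rank at most one.}
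\]
In particular, $\dim(F^1\cap H_\CC)\le\frac12\dim H$.

{\bf Step 4.} Since $\theta$ preserves $H_\CC$, we have
\[
H_\CC=(F^1\cap H_\CC)\oplus(I^{0,1}\cap H_\CC).
\]
Complex conjugation maps the second summand onto $I^{1,0}\cap H_\CC$, which lies in the first. Together with Step 3, this shows that both summands have dimension $\frac12\dim H$. So every $p_\sigma$ has rank one, and $F^1\cap H_\CC=I^{1,0}\cap H_\CC$. Therefore $H$ is a Hodge substructure of $I^{1,0}\oplus I^{0,1}$, and it is polarisable.

Its Weil operator is
\[
\sqrt{-1}\,(2\theta-1)=\bigoplus_\sigma\sqrt{-1}\,(2p_\sigma-1)\otimes1 .
\]
This operator is real and has square $-1$, and each $2p_\sigma-1$ is traceless. Hence it is the transpose of an element $q\in\cS$, and $H=H^1(T_q,\QQ)$ as Hodge structures. A complex torus with polarisable $H^1$ is algebraic.
\end{proof}

\subsection{Algebraic members of the twistor family.}

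\begin{lemma}\label{imaginary}
Let $E\subset\End_\QQ(M)$ be a rational subspace and let $q\in E_\RR$ satisfy $q^2=-1$. If the torus $(M_\RR/\Lambda,q)$ is algebraic, then $E$ contains an operator all of whose eigenvalues are non-zero and purely imaginary.
\end{lemma}

\begin{proof}
Let $\psi\in\wt M^*$ be a polarisation, so that $\psi(x,qy)$ is symmetric and positive definite. The operators $b\in E$ for which $\psi(x,by)$ is symmetric form a rational subspace, whose real span contains $q$. Choose $b$ in this subspace so close to $q$ that $s(x,y):=\psi(x,by)$ is positive definite. Then $b$ is invertible. The form $s(bx,y)=\psi(bx,by)$ is alternating, so $b$ is skew-symmetric with respect to the scalar product $s$.
\end{proof}

\begin{prop}\label{algebraic points}
Conditions (3) and (4) of Theorem~\ref{main} are equivalent.
\end{prop}

\begin{proof}
Suppose that $T_q$ is algebraic, and apply Lemma~\ref{imaginary} to $E=D_0$. We obtain $b\in D_0$ such that all eigenvalues of $b^2$ on $M_\CC$ are negative real numbers. These eigenvalues are exactly the numbers $\sigma(b^2)$.

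Conversely, let $b$ be as in (4) and put $t:=-b^2$. The field $\QQ(t)$ is totally real and $t$ is totally positive. So $R:=\QQ[b]\subset D$ is a CM-field, with complex conjugation $b\mapsto-b$. Let $t^{1/2}\in\QQ(t)_\RR\subset K_\RR$ be the totally positive square root of $t$. Then $q:=t^{-1/2}b$ belongs to $\cS$.

Identify $M$ with $R^n$ as a vector space over $R$ and put
\[
\psi(x,y):=\operatorname{Tr}_{R/\QQ}\Bigl(b\sum_jx_j\bar y_j\Bigr).
\]
This rational form is alternating, and $\psi(qx,qy)=\psi(x,y)$. Moreover,
\[
\psi(x,qx)=\operatorname{Tr}\Bigl(t^{1/2}\sum_jx_j\bar x_j\Bigr)>0\qquad\text{for }x\ne0 .
\]
Thus $\psi$ polarises $T_q$.
\end{proof}

It remains to put the pieces together.

\begin{proof}[Proof of Theorem~\ref{main}]
The first assertion and the implication (3)$\implies$(1) are contained in Proposition~\ref{construction}. The implication (1)$\implies$(2) is trivial, and (3)$\iff$(4) is Proposition~\ref{algebraic points}. Let us prove (2)$\implies$(3).

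If $D\simeq\Mat_2(\QQ)$, then (4) holds with $b=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, and hence so does (3). Assume that $D\not\simeq\Mat_2(\QQ)$.

Every subgroup of finite index in $\Gamma\times\Delta$ contains a product $\Gamma'\times\Delta'$ of subgroups of finite index. By the Riemann existence theorem, a connected finite unramified covering of a normal variety is again a normal variety. So (2) provides a normal variety $X$ with $\pi_1(X)\simeq\Gamma'\times\Delta'$. By Lemma~\ref{cup} and \eqref{pair},
\[
H^1(X,\QQ)=M^*\oplus H^1(\Delta',\QQ),\qquad C(X)=C_M\oplus C(\Delta').
\]
Proposition~\ref{rigidity} now gives (3).
\end{proof}

\section{Examples of quasi-K\"ahler groups which are not quasi-projective}\label{examples section}

If $K$ is totally real, every $b\in D_0$ close to a point of $\cS$ satisfies condition (4) of Theorem~\ref{main}. So we have to use a field with a complex place. Let
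\[
K=\QQ(i,\rho),\qquad i^2=-1,\quad\rho^2=3+9i .
\]
The prime $3$ is inert in $\QQ(i)$, and $\rho^2=3(1+3i)$ has valuation one there. Hence $K$ has degree four and has a single place $v$ above $3$. The element $\rho$ is a uniformiser at $v$, and the residue field is $\mathbb F_9$.

\begin{lemma}\label{arithmetic}
Let $D$ be a quaternion algebra over this field $K$ which is ramified at $v$. Then $D$ does not satisfy condition (4) of Theorem~\ref{main}.
\end{lemma}

\begin{proof}
We first check that $\QQ$ is the only totally real subfield of $K$. As $i\in K$, any other one would be a real quadratic field $\QQ(\sqrt n)$, and then $K=\QQ(i,\sqrt n)$. This gives $3+9i=nu^2$ with $u\in\QQ(i)$. Taking norms, we find that $90$ is the square of a rational number, which is false.

Next, $1+3i$ is a square in $\QQ_3(i)$ by Hensel's lemma, so $K_v=\QQ_3(i,\sqrt3)$. The group $\QQ_3^*/(\QQ_3^*)^2$ is generated by $-1$ and $3$. Therefore every rational number is a square in $K_v$.

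Suppose that $b\in D_0$ satisfies (4). Then $\QQ(b^2)$ is totally real, so $b^2\in\QQ$, and $b^2=z^2$ for some $z\in K_v$. Hence $(b-z)(b+z)=0$ in $D\otimes_KK_v$. Both factors are non-zero, because a non-zero pure quaternion is not central. This is impossible in a division algebra.
\end{proof}

The algebra $(1+i,\rho)$ from the introduction has generators $e,f$ and relations $e^2=1+i$, $f^2=\rho$, $ef=-fe$. Since $(1+i)^4\equiv-1\pmod 3$, the unit $1+i$ is not a square in $\mathbb F_9$. As $\rho$ is a uniformiser, this algebra is ramified at $v$.

\begin{thrm}\label{counterexample}
There exist infinitely many pairwise non-commensurable torsion-free nilpotent groups $\Gamma$, of class two and rank $28$, with the following properties.
\begin{itemize}
\item[(1)] $\Gamma$ is the fundamental group of an aspherical quasi-K\"ahler manifold of dimension $20$.
\item[(2)] If $\Delta$ is any finitely generated group, then $\Gamma\times\Delta$ is not commensurable with the fundamental group of a normal variety. In particular, $\Gamma$ is not quasi-projective.
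\item[(3)] The profinite completion of $\Gamma$ is not the \'etale fundamental group of a normal complex variety.
\item[(4)] $\Gamma$ is a lattice in a simply connected nilpotent Lie group which also contains a quasi-projective lattice.
\end{itemize}
\end{thrm}

\begin{proof}
Take $D$ as in Lemma~\ref{arithmetic}, and let $\Gamma$ be a Heisenberg lattice of $M=D$. Here $\dim M=16$ and $\dim Z=12$, so $\dim_\CC U_q=8+12$. Properties (1) and (2) follow from Theorem~\ref{main}.

Any set of finite places of $K$ of even cardinality is the ramification set of a quaternion algebra. Since $K$ has finitely many automorphisms, we get infinitely many $D$ which are pairwise non-isomorphic as $\QQ$-algebras. By \eqref{pair} and Lemma~\ref{linear algebra}, the commensurability class of $\Gamma$ determines the $\QQ$-algebra $D$. So there are infinitely many commensurability classes.

Let us prove (3). Suppose that $X$ is a normal variety and that $\pi_1(X)$ has the same profinite completion as $\Gamma$. For a finitely generated group $\Pi$, the lower central quotients of its pro-$p$ completion are the groups $(\Pi_k/\Pi_{k+1})\otimes\ZZ_p$. By Lemma~\ref{cup}, the pairs $(H^1(X,\QQ),C(X))$ and $(M^*,C_M)$ become isomorphic over every $\QQ_p$.

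Put $D':=\cA(H^1(X,\QQ),C(X))$. By Lemma~\ref{linear algebra}, $D'\otimes\QQ_p\simeq D\otimes\QQ_p$ for all $p$. For $p=3$ this is a quaternion division algebra with centre $K_v$. So $D'$ is a quaternion algebra over a quartic field $K'$, ramified at the only place above $3$. The fields $K$ and $K'$ have the same zeta function, because $K'\otimes\QQ_p\simeq K\otimes\QQ_p$ for all $p$. A number field of degree at most six is determined by its zeta function (\cite{Pe}), so $K'\simeq K$. Thus Lemma~\ref{arithmetic} applies to $D'$.

On the other hand, $M':=H_1(X,\QQ)$ is a $D'$-module. We have $C(X)=C_{M'}$, since this equality can be checked over $\QQ_3$. By Propositions~\ref{rigidity} and~\ref{algebraic points}, the algebra $D'$ satisfies condition (4) of Theorem~\ref{main}, a contradiction.

For the last property, note that $K$ has no real places, so $D_\RR\simeq\Mat_2(K)_\RR$. Hence $N$ also contains a Heisenberg lattice of the free module of rank one over $\Mat_2(K)$. That lattice is quasi-projective by Theorem~\ref{main}, as $\Mat_2(K)$ contains a pure quaternion with square $-1$.
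\end{proof}

The obstruction was found in $H^1$, but flat K\"ahler manifolds allow us to remove this cohomology group.

\begin{cor}
There is an aspherical quasi-K\"ahler manifold with $b_1=0$ whose fundamental group is not commensurable with that of any normal variety.
\end{cor}

\begin{proof}
Take $\Gamma$ and $U_q$ from Theorem~\ref{counterexample}. The map $(x,w)\mapsto(-x,w)$ normalises the action \eqref{action} of $\Gamma$ and commutes with the translations of $Z_\CC$. So it defines an involution $\iota$ of $U_q$ which extends to $\overline U_q$. It acts on $H^1(U_q,\QQ)$ as $-1$.

Let $T'/G$ be a flat K\"ahler threefold with $b_1=0$, where the dihedral group $G$ of order eight acts freely on a torus $T'$ (\cite{CD}; see also \cite{Ro}, Subsection 1.2). Let $G$ act on $U_q$ through a surjection onto $\{1,\iota\}$. Then $(U_q\times T')/G$ is aspherical, is compactified by the K\"ahler manifold $(\overline U_q\times T')/G$, and has $b_1=0$. Its fundamental group contains $\Gamma\times\ZZ^6$ with finite index.
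\end{proof}

Our last example is smaller, and it works for a different reason. The twistor family now has algebraic members, but none of them is compatible with a certain involution. It is a relative of the bundles over the product of a torus and its dual which Voisin used in \cite{V06}.

\begin{thrm}\label{index two}
There is an aspherical quasi-K\"ahler manifold of dimension $8$ whose fundamental group is not that of any normal variety, but has a quasi-projective subgroup of index two.
\end{thrm}

\begin{proof}
{\bf Step 1.} This time let $K=\QQ[t]/(t^4+t+1)$. The polynomial is irreducible modulo $2$ and has no real roots. Its resolvent cubic $y^3-4y-1$ is irreducible. So $K$ is a totally imaginary quartic field without quadratic subfields.

Take $D=\Mat_2(K)$, $M=K^2$, $\Lambda=\OO_K^2$ and $L=\OO_K$, as in the first example of Subsection~\ref{first examples}. The Heisenberg lattice $\Gamma$ is quasi-projective, by Theorem~\ref{main} with $b=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

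{\bf Step 2.} Choose $j\in K_\RR\simeq\CC^2$ with $j^2=-1$ and put $q=\diag(j,-j)\in\cS$. Then $T_q=S\times\overline S$ is the quaternionic double (\cite{SV}; \cite{Ro}, Section 3) of the torus $S=(K_\RR/\OO_K,j)$.

The operator $\varepsilon=\diag(1,-1)$ commutes with $q$ and changes the sign of $c$. Hence the map $e(x,w):=(\varepsilon x,-w)$ is holomorphic, and it conjugates the action \eqref{action} of $(\lambda,\mu)$ to that of $(\varepsilon\lambda,-\mu)$. Put $n:=((\frac12,0),0)\in N$ and $\gamma:=n\circ e$. We have
\[
n\,(\lambda,\mu)\,n^{-1}=(\lambda,\mu+\lambda_2),\qquad\gamma^2=((1,0),0)\in\Gamma .
\]
So $\gamma$ normalises $\Gamma$, and $\widetilde\Gamma:=\langle\Gamma,\gamma\rangle$ contains $\Gamma$ with index two.

The involution of $U_q$ induced by $\gamma$ inverts the structure group $(\CC^*)^4$, so it extends to $\overline U_q$. It has no fixed points, since it covers the map $(x_1,x_2)\mapsto(x_1+\frac12,-x_2)$ of $T_q$. Thus $U_q/\gamma$ is an aspherical quasi-K\"ahler manifold with fundamental group $\widetilde\Gamma$. It is fibred over the flat K\"ahler fourfold $T_q/\gamma$ with fibre $(\CC^*)^4$.

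{\bf Step 3.} Suppose that $\widetilde\Gamma$ is the fundamental group of a normal variety, and let $X$ be its double covering with group $\Gamma$. By Proposition~\ref{rigidity}, the Hodge structure on $H^1(X,\QQ)=M^*$ is that of an algebraic torus $T_{q'}$ with $q'\in\cS$. The covering involution acts on $H_1(X,\QQ)=M$ as $\varepsilon$, so $q'$ commutes with $\varepsilon$. This means that $q'\in E_\RR$, where
\[
E:=\{\diag(a,-a)\mid a\in K\}.
\]
By Lemma~\ref{imaginary} there is $a\in K$ such that all $\sigma(a)$ are non-zero and purely imaginary. The field $\QQ(a^2)$ is totally real, hence equal to $\QQ$. Then $\QQ(a)$ is a quadratic subfield of $K$, a contradiction.
\end{proof}

\begin{rmk}
We do not know the smallest dimension of a quasi-K\"ahler manifold whose fundamental group is not quasi-projective. By Theorem~\ref{index two} it is at most eight.
\end{rmk}

\end{document}
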